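\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Khr}{\overline{\mathit{Kh}}}
\newcommand{\hfk}{\widehat{\mathit{HFK}}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\var}{\operatorname{var}}

\title{Khovanov homology and twist knot detection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Khovanov homology, together with the degree of the Alexander polynomial, detects every twist knot with an odd number of crossings, and more generally a two-parameter family of genus-1 two-bridge knots. HOMFLY homology with mod 2 coefficients detects each of these knots by itself. Earlier knot detection theorems for these theories concern homology groups of dimension at most nine, whereas here the dimension is unbounded. The proof rests on an inequality between derivatives of the Jones polynomial at $1$ and at $-1$, whose equality case determines the sutured Floer homology of a Seifert surface complement.
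\end{abstract}

\maketitle

\section{Introduction}

Which knots can be recognized from their homological invariants? Knot Floer homology and Khovanov homology both detect the unknot \cite{os-genus,km}, the trefoils and the figure eight \cite{ghiggini,bs-trefoil,bdlls}, and the cinquefoils \cite{frw,bhs}. Baldwin and Sivek \cite{bs} obtained the first results for non-fibered knots. Among other things, they showed that both theories detect $5_2$. They also showed that each pretzel knot $P(-3,3,2n+1)$ is detected by Khovanov homology together with the degree of the Alexander polynomial, and by HOMFLY homology alone.

In all of these theorems the reduced homology of the knot has dimension at most nine. The proofs depend on this smallness: the top summand of knot Floer homology has dimension one or two, which leaves few possibilities for the complement of a Seifert surface. Detection is expected to hold well beyond this range. For example, Chernov and Maguire \cite{cm} conjecture that Khovanov homology detects all twist knots.

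In this paper we give a method which needs no bound on the dimension. We prove that:
\begin{itemize}
\item Khovanov homology and the degree of the Alexander polynomial together detect each of the twist knots $3_1,5_2,7_2,9_2,\dots$.
\item HOMFLY homology detects each of these knots.
\item The same holds for every genus-1 two-bridge knot of nonzero signature, such as $7_4$ or $9_5$, outside an explicit set of arithmetic exceptions.
\end{itemize}
To our knowledge, these are the first such results for knots whose homology is arbitrarily large, and the first for infinitely many alternating knots.

\subsection{Results}

Given integers $m,n\geq1$, let $K_{m,n}$ be the boundary of a plumbing of two unknotted annuli with framings $m$ and $n$. It has Alexander polynomial
\[ mn\,t-(2mn-1)+mn\,t^{-1} \]
and determinant $4mn-1$. Up to mirroring, these are the genus-1 two-bridge knots of nonzero signature, and $K_{1,n}$ is the twist knot with $2n+1$ crossings.

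\begin{definition}\label{def:exceptional}
The pair $(m,n)$ is \emph{exceptional} if there are positive integers $k_1,k_2,k_3$ with
\begin{align*}
mn&=(k_1+1)(k_2+1)(k_3+1)-k_1k_2k_3,\\
k_1k_2k_3&=mn\,(m+n-2-k_1-k_2-k_3).
\end{align*}
\end{definition}

We check in Appendix~\ref{sec:arithmetic} that an exceptional pair with $m\leq n$ satisfies
\[ m\geq 8 \quad\text{and}\quad 4n^2<m^3. \]
In particular, no twist knot is exceptional, and each $m$ belongs to only finitely many exceptional pairs. Let $\F=\Z/2\Z$. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $(m,n)$ is not exceptional. Let $K\subset S^3$ be a knot with the same Alexander and Jones polynomials as $K_{m,n}$, and suppose that
\[ \dim\Khr(K;\F)=\det(K). \]
Then $K=K_{m,n}$.
\end{theorem}

The displayed condition holds for quasi-alternating knots \cite{mo}, so $K_{m,n}$ is the only quasi-alternating knot with its Alexander and Jones polynomials. Theorem~\ref{thm:main} also yields the detection results listed above.

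\begin{theorem}\label{thm:kh}
Suppose that $(m,n)$ is not exceptional, and that
\[ \Khr(K;\F)\cong\Khr(K_{m,n};\F) \]
as bigraded vector spaces. If $\Delta_K(t)$ has degree $1$, then $K=K_{m,n}$.
\end{theorem}

\begin{theorem}\label{thm:homfly}
Suppose that $(m,n)$ is not exceptional, and that the reduced HOMFLY homology of $K$ satisfies
\[ \bar H(K;\F)\cong\bar H(K_{m,n};\F) \]
as triply graded vector spaces. Then $K=K_{m,n}$.
\end{theorem}

Only two numbers are needed from the Jones polynomial $V_K(t)$, namely
\[ v(K)=\tfrac1{36}\big(V_K'''(1)+3V_K''(1)\big), \qquad w(K)=-\tfrac18V_K'(-1). \]
Both change sign under mirroring, and both equal $1$ for the left-handed trefoil $K_{1,1}$. They agree on every $K_{m,n}$, and we show that this is an extremal property.

\begin{theorem}\label{thm:inequality}
Let $K$ be a knot of signature $2$ such that $\Delta_K(t)$ has degree $1$ and $\dim\Khr(K;\F)=\det(K)$. Then $K$ has genus $1$, and
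\[ v(K)\geq w(K). \]
Suppose that equality holds, and let $F$ be a genus-1 Seifert surface for $K$. Then there is an alternating pretzel knot $P$ with $v(P)=v(K)$ whose standard genus-1 surface has the same Seifert form as $F$. Moreover, the complements of the two surfaces have isomorphic sutured Floer homology, with its relative $\mathrm{Spin}^c$ grading.
\end{theorem}

\begin{remark}
We have not been able to remove the hypothesis on $\Delta_K(t)$ from Theorem~\ref{thm:kh}. The question of whether Khovanov homology alone detects infinitely many knots therefore remains open. Our argument also needs a definite Seifert form, so it says nothing about twist knots with an even number of crossings.
\end{remark}

\subsection{Proof outline}

Let $K$ be as in Theorem~\ref{thm:inequality}, and let $N$ be the leading coefficient of $\Delta_K(t)$. Dowlin's spectral sequence \cite{dowlin} implies that $K$ has a genus-1 Seifert surface $F$, whose complement has sutured Floer homology of dimension $N$. This homology is supported on a set $S$ of $N$ points in a rank-2 lattice. The Seifert form puts a Euclidean metric on the lattice, so $S$ has a variance, which we denote by $\var(F)$.

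There is a pretzel surface $F_k$, bounded by an alternating knot $P_k$, with the same Seifert form as $F$. By following $v$, $w$, and the variance along a sequence of surgeries from $F_k$ to $F$, we prove that
\begin{equation}\label{eq:key}
(9N-3)\big(v(K)-w(K)\big)=6N\big(\var(F)-\var(F_k)\big)+2(N-1)\big(w(P_k)-w(K)\big).
\end{equation}
Both terms on the right are nonnegative. For the first, $S$ contains one point from each coset of a certain sublattice, and the corresponding set for $F_k$ consists of the points closest to the centroid. For the second, the branched double cover of $K$ is an L-space bounding a definite 4-manifold, so its correction terms bound its Casson--Walker invariant. This gives Theorem~\ref{thm:inequality}.

In the setting of Theorem~\ref{thm:main}, it follows that $S$ is an $m\times n$ rectangle. The rectangle is narrow enough in three directions that the corresponding norm-minimizing surfaces are planar. Theorems on surgery in solid tori and on band sums then show that $F$ is a plumbing of two unknotted annuli.

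\begin{remark}
Several ingredients have close precedents. The use of Dowlin's spectral sequence, the manifold $M_F$ of \S\ref{sec:identify}, and the passage from HOMFLY homology to Khovanov homology follow \cite{bs}. The numbers $v$ and $w$ are essentially evaluations of the 2-loop polynomial. Ohtsuki \cite{ohtsuki} computed this polynomial for genus-1 knots, and Ito \cite{ito} applied these two evaluations to cosmetic crossings. Lescop \cite{lescop-genus} studied related invariants coming from the torsion of a genus-1 Seifert surface complement. Our Theorem~\ref{thm:variance} belongs to this circle of ideas, though we derive it directly from surgery formulas. Greene and Watson \cite{gw} combined torsion, the Casson--Walker invariant, and correction terms to study thin knots. Finally, Merz and Santoro \cite{ms} recently used a different band surgery argument to recover twist knots from their $0$-surgeries.
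\end{remark}

\subsection{Conventions}

Floer homology has coefficients in $\Q$ unless stated otherwise. Alexander polynomials are symmetrized, with $\Delta_K(1)=1$, and $a_2(K)=\frac12\Delta_K''(1)$. The left-handed trefoil has signature $2$ and Jones polynomial $t^{-1}+t^{-3}-t^{-4}$. We write $\lambda$ for the Casson--Walker invariant in Walker's normalization, which is twice Casson's.

\subsection{Organization}

In \S\ref{sec:background}, we review sutured Floer homology and define the variance. In \S\ref{sec:pretzel}, we study the pretzel surfaces. We relate the variance to the Jones polynomial in \S\ref{sec:variance}, and prove Theorem~\ref{thm:inequality} in \S\ref{sec:inequality}. In \S\ref{sec:identify}, we recover $K_{m,n}$ from its sutured Floer homology. Theorems~\ref{thm:main} and \ref{thm:kh} are proved in \S\ref{sec:kh}, and Theorem~\ref{thm:homfly} in \S\ref{sec:homfly}. Appendix~\ref{sec:arithmetic} treats the exceptional pairs.

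\section{Background on sutured Floer homology}\label{sec:background}

Let $F$ be a genus-1 Seifert surface for a knot $K\subset S^3$, with neighborhood $F\times[-1,1]$. For a curve $x\subset F$ we write $x^\pm=x\times\{\pm1\}$. Let
\[ \theta(x,y)=\lk(x^+,y),\qquad Q(x,y)=\theta(x,y)+\theta(y,x) \]
be the Seifert form and its symmetrization, and set
\[ N=\det\theta=a_2(K),\qquad D=\det Q=4N-1. \]
We call $F$ \emph{definite} if $Q$ is positive definite, and we assume this throughout the section. Then $N\geq1$, and $F$ has minimal genus.

Let $(M,\gamma)$ be the sutured complement of $F\times[-1,1]$, with $R_\pm=F\times\{\pm1\}$. It is taut, and $H_2(M)=0$. Linking numbers identify
\[ H:=H_1(M)\cong\operatorname{Hom}(H_1(F),\Z),\qquad H^1(M)\cong H_1(F). \]
The images $\Lambda_\pm\subset H$ of $H_1(R_\pm)$ have index $N$. We equip $H$ with the positive definite form $Q^*=D\,Q^{-1}$, whose matrix is the adjugate of that of $Q$. We abbreviate $Q(x,x)$ to $Q(x)$, and likewise for $Q^*$. Since the adjugate is linear on $2\times2$ matrices, we have
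\begin{equation}\label{eq:similar}
Q^*(x^\pm)=N\,Q(x)\quad\text{for all }x\in H_1(F;\Q).
\end{equation}

Up to homotopy, $M$ is built from $R_-$ by attaching equally many 1-cells and 2-cells. The determinant of the resulting boundary map over $\Z[H]$ is the torsion
\[ \tau(F)=\sum_{s\in H}c_s\,[s]. \]
It is well defined up to translation once we fix its sign by $\sum c_s=N$.

\begin{theorem}[\cite{juhasz-decomp,juhasz-polytope,fjr}]\label{thm:sfh}
The space $\SFH(M,\gamma)$ is graded by an affine copy of $H$, and has the following properties.
\begin{enumerate}
\item It is isomorphic to $\hfk(K,1)$, and its graded Euler characteristic is $\pm\tau(F)$.
\item Each nonzero $u\in H^1(M)$ is dual to a groomed surface which decomposes $(M,\gamma)$ into a taut sutured manifold $(M',\gamma')$. Here $\SFH(M',\gamma')$ is the summand of $\SFH(M,\gamma)$ lying over the points of its support at which $u$ is smallest.
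\item If $\dim\SFH(M',\gamma')=1$, then $(M',\gamma')$ is a product.
\end{enumerate}
\end{theorem}

Since $\gamma$ is connected, a groomed surface meets each of $R_\pm$ in parallel, coherently oriented, nonseparating closed curves. Any other boundary components lie in $\gamma$ and are parallel to the suture.

\begin{lemma}\label{lem:transversal}
Suppose that $\dim\SFH(M,\gamma)=N$. Then its support $S\subset H$ contains exactly one point from each coset of $\Lambda_+$, and exactly one from each coset of $\Lambda_-$. Moreover, $\tau(F)=\sum_{s\in S}[s]$.
\end{lemma}

\begin{proof}
This is observed in \cite{fjr}, and we recall the argument. If a nontrivial character $\chi$ of $H$ is trivial on $\Lambda_-$, then $H_0(R_-;\chi)\neq0=H_0(M;\chi)$. Thus $(M,R_-)$ is not acyclic with these coefficients, and $\chi(\tau(F))=0$. By Poincar\'e duality, the same holds for nontrivial characters which are trivial on $\Lambda_+$. It follows that the $c_s$ sum to $1$ over each of the $N$ cosets of either sublattice. Since the total dimension is $N$, each coset carries exactly one generator.
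\end{proof}

\begin{definition}
Let $z=\frac1N\sum c_s\,s\in H\otimes\Q$ be the centroid of $\tau(F)$. The \emph{variance} of $F$ is
\[ \var(F)=\frac1N\sum_{s\in H}c_s\,Q^*(s-z). \]
\end{definition}

\section{The pretzel surfaces}\label{sec:pretzel}

Let $k=(k_1,k_2,k_3)$ be a triple of nonnegative integers, and put $p_i=2k_i+1$. Let $F_k$ consist of two disks joined by three bands with $p_1,p_2,p_3$ half-twists, of the handedness which makes $F_k$ definite. Its boundary $P_k$ is an alternating pretzel knot, and
\[ P_{(m-1,n-1,0)}=K_{m,n}. \]

We record a cycle on $F_k$ by its multiplicities on the bands, so that
\[ H_1(F_k)=\{u\in\Z^3\mid u_1+u_2+u_3=0\},\qquad H=\Z^3/\langle(1,1,1)\rangle. \]
The standard generators $e_i\in H$ are the meridians of the bands. We have
\[ Q(u)=\sum p_iu_i^2,\qquad Q^*(s)=p_1(s_2-s_3)^2+p_2(s_3-s_1)^2+p_3(s_1-s_2)^2, \]
and therefore
\begin{equation}\label{eq:N}
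D=p_1p_2+p_2p_3+p_3p_1,\qquad N=(k_1+1)(k_2+1)(k_3+1)-k_1k_2k_3.
\end{equation}

\begin{lemma}\label{lem:form}
Every definite genus-1 Seifert surface has the same Seifert form as some $F_k$, suitably oriented.
\end{lemma}

\begin{proof}
A positive definite lattice of rank 2 has an obtuse superbase, meaning three generators which sum to zero and have nonpositive pairwise products \cite{cs}. Thus $Q$ is isomorphic to $\sum p_iu_i^2$ for some integers $p_i\geq0$. The $p_i$ have the same parity because $Q$ is even, and they are odd because $D$ is odd. Finally, $\theta$ is determined by $Q$ and the intersection form.
\end{proof}

The torsion of $F_k$ is supported on a hexagon, as computed in \cite{fjr}.

\begin{lemma}\label{lem:hexagon}
Let $S_k\subset H$ be the image of $\{s\in\Z^3\mid 0\leq s_i\leq k_i\}$. Then $\tau(F_k)=\sum_{s\in S_k}[s]$.
\end{lemma}

\begin{proof}
The complement of $F_k$ retracts onto a theta graph whose edges $r_1,r_2,r_3$ pass between consecutive bands, so that $r_ir_{i-1}^{-1}$ is a meridian of the $i$th band. With a suitable cyclic ordering, $R_-$ retracts onto a theta graph whose edges are homotopic to $(r_ir_{i-1}^{-1})^{k_i}r_i$. Writing $t_i=[e_i]$, the matrix of Fox derivatives has determinant
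\[ \prod_i(1+t_i+\dots+t_i^{k_i})-\prod_i(t_i+\dots+t_i^{k_i}). \]
This is the sum over those points of the box which have some coordinate equal to zero. These points map bijectively onto $S_k$.
\end{proof}

In particular, $S_k$ has $N$ points. The proof of Lemma~\ref{lem:transversal} shows that it meets each coset of $\Lambda_\pm$ once. It is symmetric about its centroid $z_k=\frac12(k_1,k_2,k_3)$.

\begin{proposition}\label{prop:voronoi}
Suppose that $F$ has the same Seifert form as $F_k$, and that $\dim\SFH(M,\gamma)=N$. Then
\[ \var(F)\geq\var(F_k), \]
with equality only if the support $S$ is a translate of $S_k$.
\end{proposition}

\begin{proof}
We first compare centroids. Since $\theta-\theta^T$ is unimodular, we have $\Lambda_++\Lambda_-=H$. Thus $\Lambda_+\cap\Lambda_-$ has index $N^2$, and so it equals $NH$. By Lemma~\ref{lem:transversal}, the sums of the elements of $S$ and of $S_k$ agree modulo both $\Lambda_+$ and $\Lambda_-$. Their centroids therefore differ by an element of $H$, and after translating $S$ we may assume that both equal $z_k$.

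With indices taken mod 3, the vectors
\[ \ell_i=(k_i+1)e_i-k_{i-1}e_{i-1} \]
are pushoffs of the three cycles which each run through two bands. They generate one of $\Lambda_\pm$, which we call $\Lambda$. It suffices to show that each point of $S_k$ is strictly closer to $z_k$ than is any other point in its coset of $\Lambda$.

By \eqref{eq:similar}, the $\ell_i$ form an obtuse superbase of $\Lambda$. The open Voronoi cell of $\Lambda$ is therefore given by the three inequalities $|2Q^*(x,\ell_i)|<Q^*(\ell_i)$; see \cite{cs}. We verify these for $x\in S_k-z_k$, taking $i=1$ by symmetry. We compute that
\[ 2Q^*(e_1,\ell_1)=D+p_3,\qquad 2Q^*(e_2,\ell_1)=-(p_1+p_3),\qquad 2Q^*(e_3,\ell_1)=-(D-p_1). \]
Since $x=\sum x_ie_i$ with $|x_i|\leq k_i/2$, it follows that
\begin{align*}
|2Q^*(x,\ell_1)|&\leq\tfrac12\big(k_1(D+p_3)+k_2(p_1+p_3)+k_3(D-p_1)\big)\\
&=\tfrac14\big((p_1+p_3)D-D-p_1p_3-2p_3\big).
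\end{align*}
This is less than $\frac14(p_1+p_3)(D+1)=N(p_1+p_3)=Q^*(\ell_1)$, as required.
\end{proof}

Next we compute $v$ and $w$. Suppose that $K_\pm$ differ by a crossing change, with oriented resolution $K'\cup K''$. Then
\begin{equation}\label{eq:crossing}
v(K_-)-v(K_+)=\tfrac12\big(a_2(K_+)+a_2(K_-)+\lk(K',K'')^2\big)-a_2(K')-a_2(K'');
\end{equation}
see \cite[\S7]{lescop-surgery} and \cite{iw}.

\begin{lemma}\label{lem:vw}
We have $v(P_k)=w(P_k)=\frac12\big(N(k_1+k_2+k_3+2)+k_1k_2k_3\big)$.
\end{lemma}

\begin{proof}
All three quantities equal $1$ when $k=(0,0,0)$. Raising $k_3$ by one replaces $P_k=K_+$ with a knot $K_-$. The oriented resolution $L_j$ bounds an unknotted annulus with framing $j=k_1+k_2+1$, and $N$ increases by $j$. By symmetry, it is enough to show that each of the three quantities increases by $N+\frac12j(j+1)$.

For $v$ this is \eqref{eq:crossing}. For the right side it follows from $N=j(k_3+1)+k_1k_2$. For $w$, write Jones polynomials in the variable $q=t^{-1}$, so that $8w$ is the derivative at $q=-1$. The skein relation, applied to $K_\pm$ and to the links $L_j$, gives
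\[ V_{K_-}=q^2V_{K_+}+f_j,\qquad f_0=1-q^2,\qquad f_j=q^2f_{j-1}+q(q-1)^2. \]
By induction, $f_j(-1)=-4j$ and $f_j'(-1)=2+4j(j+1)$. Since $V_{K_+}(-1)=-D$, the derivative increases by $2D+2+4j(j+1)=8N+4j(j+1)$.
\end{proof}

\section{The variance and the Jones polynomial}\label{sec:variance}

Our goal in this section is the following identity, which involves no hypothesis on Floer homology.

\begin{theorem}\label{thm:variance}
Among definite genus-1 Seifert surfaces $F$ with a given Seifert form, the quantity
\[ 6N\var(F)-(9N-3)\,v(\partial F)+(7N-1)\,w(\partial F) \]
is constant.
\end{theorem}

View $F$ as a disk with two bands, whose cores form a 2-component string link. Such string links are classified up to link homotopy by their linking number \cite{hl}. Two surfaces with the same Seifert matrix are therefore related by isotopies and by moves which pass a band through itself while preserving its framing.

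Each move is realized by $\epsilon$-surgery, with $\epsilon=\pm1$, on an unknot $J\subset M$. This unknot bounds a disk which the band crosses twice, in opposite directions. Tubing the disk along the band produces a genus-1 Seifert surface $G\subset M$ for $J$. We write $\delta$ for the change in a quantity under this surgery.

Let $\omega$ be the Seifert form of $G$, and let $x,y$ be a symplectic basis of $H_1(G)$. Note that $\det\omega=a_2(J)=0$. Regarding $x$ and $y$ also as elements of $H\cong\Z^2$, we set
\begin{align*}
\kappa&=\det(x,y),\\
B&=\omega(x,x)\,Q^*(y)+\omega(y,y)\,Q^*(x)-\big(\omega(x,y)+\omega(y,x)\big)\,Q^*(x,y).
\end{align*}
We will express the changes in all three invariants in terms of $B$ and $\kappa^2$.

\begin{lemma}\label{lem:dvar}
We have $\delta\var=-2\epsilon\,(B-D\kappa^2/N)$.
\end{lemma}

\begin{proof}
Given a primitive class $u\in H^1(M)$, let $\tau_u(t)=\sum c_st^{u(s)}$. The second derivative of $\log\tau_u(e^h)$ at $h=0$ is
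\[ C(u)=\frac1N\sum c_s\,u(s-z)^2. \]
This is a quadratic form in $u$, and in matrix notation $\var(F)=\operatorname{tr}(Q^*C)$.

Let $\mathcal O$ be the localization of $\Q[t^{\pm1}]$ at the ideal $(t-1)$. Since $\tau_u(1)\neq0$, the pair $(M,R_-)$ is acyclic with coefficients in $\mathcal O$. Disjoint 1-cycles in the infinite cyclic cover thus have an equivariant linking number in $\mathcal O$, obtained by intersecting one cycle with a 2-chain which the other bounds modulo $R_-$. Let $\ell_J$ be the equivariant linking number of a lift of $J$ with its longitude. The module $H_1(M\setminus J,R_-;\mathcal O)$ is freely generated by the meridian of $J$, and the surgery curve is $\epsilon+\ell_J$ times this generator. The surgery therefore multiplies $\tau_u$ by $1+\epsilon\ell_J$, up to a power of $t$.

The class
\[ \zeta=u(y)\,x-u(x)\,y\in H_1(G) \]
can be written as $j[c]$, where $j\in\Z$ and $c\subset G$ is a nonseparating curve with $u(c)=0$. Cutting $G$ along $c$ gives a pair of pants which lifts to the cover. It provides a homology from the lift of $J$ to $1-t^j$ times a lift of $c$, up to sign. The longitude of $J$ bounds a disjoint parallel copy of $G$, to which the same applies. Hence
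\[ \ell_J=(1-t^j)(1-t^{-j})\,\ell_c, \]
where $\ell_c$ is the equivariant linking number of $c$ with its pushoff $c'$ from $G$.

To evaluate $\ell_c$ at $t=1$, choose $\eta\in H_1(F;\Q)$ so that $\eta^-$ is homologous to $c$ in $M$. By \eqref{eq:similar},
\[ \ell_c(1)=\lk(c-\eta^-,c')=\omega(c,c)-\tfrac12Q(\eta)=\omega(c,c)-\frac{Q^*(c)}{2N}. \]
In dual coordinates on $H^1(M)$ and $H$ we have $\zeta=\kappa\,(u_2,-u_1)$, so $Q^*(\zeta)=\kappa^2Q(u)$. Since $(1-e^{jh})(1-e^{-jh})=-j^2h^2+O(h^4)$, we conclude that
\[ \delta C(u)=-2\epsilon\left(\omega(\zeta,\zeta)-\frac{\kappa^2Q(u)}{2N}\right). \]
Now take the trace against $Q^*$. The form $u\mapsto\omega(\zeta,\zeta)$ contributes $B$, and $\operatorname{tr}(Q^*Q)=2D$.
\end{proof}

The invariant $w$ is governed by the branched double cover. Mullins \cite{mullins} proved that
\[ \lambda(\Sigma_2(K))=\frac{\sigma(K)}4-\frac{V_K'(-1)}{6V_K(-1)}. \]
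When $K$ bounds a definite genus-1 surface $F$, this becomes
\begin{equation}\label{eq:mullins}
\lambda(\Sigma_2(K))=\frac12-\frac{4\,w(K)}{3D}.
\end{equation}
Recall also that $\Sigma_2(K)$ bounds the double cover $X$ of $B^4$ branched along a pushed-in copy of $F$. The manifold $X$ is a union of two 4-balls along $F\times[-1,1]$. It is simply connected and has intersection form $Q$.

\begin{lemma}\label{lem:dw}
We have $\delta w=3\epsilon\,(B-\kappa^2)$.
\end{lemma}

\begin{proof}
The manifold $\Sigma_2(K)$ is a union of two copies of $M$. Disjoint curves $c,c'$ in the same copy bound surfaces in the corresponding 4-ball. Computing with these surfaces in $X$ shows that their linking number in $\Sigma_2(K)$ is $\lk(c,c')-Q^*(c,c')/D$. Each lift of $G$ therefore has rational Seifert form $\omega-Q^*/D$, whose determinant is
\[ \det\omega-\frac BD+\frac{\kappa^2}D=-\frac{B-\kappa^2}D. \]

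The surgery on $J$ lifts to $\epsilon$-surgery on the two lifts of $J$. These bound disjoint surfaces, so surgery on one does not change the Seifert form of the other. By Walker's surgery formula \cite{walker}, each surgery changes $\lambda$ by $\epsilon\Delta''(1)$, which is $2\epsilon$ times the determinant above. Thus $\delta\lambda=-4\epsilon(B-\kappa^2)/D$, and the lemma follows from \eqref{eq:mullins}.
\end{proof}

For $v$ we use two results of Lescop \cite{lescop-surgery}. Let $\lambda_2$ be the connected degree-2 part of the Kontsevich--Kuperberg--Thurston invariant. It takes values in the 1-dimensional space of connected trivalent diagrams with four vertices.
\begin{enumerate}
\item The invariant $\lambda_2(S^3_{1/q}(K))$ is a polynomial in $q$, whose linear coefficient is a nonzero universal multiple of $v(K)$. See \cite[Theorem~7.1]{lescop-surgery} and \cite{iw}.
\item Given a genus-1 surface $F$ with symplectic basis $a,b$, let $I(F)$ be the H-shaped tree with leaves $a,b$ at one vertex and their pushoffs at the other. Suppose that $K$ and $J$ bound disjoint genus-1 surfaces $F$ and $G$, and give them slopes $1/q$ and $\epsilon$. The alternating sum of $\lambda_2$ over the surgeries on the four sublinks of $K\cup J$ is a universal multiple of $q\epsilon\,\langle I(F),I(G)\rangle$. The bracket is the sum of the connected diagrams obtained by joining the eight leaves in pairs, each weighted by the product of the linking numbers of the pairs.
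\end{enumerate}
The second statement is a special case of Lescop's formula for boundary links. Together they imply that $\delta v$ is a universal multiple of $\epsilon\,\langle I(F),I(G)\rangle$.

\begin{lemma}\label{lem:dv}
We have $\delta v=\epsilon\,(B+3\kappa^2)$.
\end{lemma}

\begin{proof}
We evaluate the bracket using the $\mathfrak{so}_3$ weight system, which is nonzero on the space of diagrams in question. Assign a vector variable in $\R^3$ to each leaf. Up to a common sign, the two trees become
\[ (\mathbf a\times\mathbf b)\cdot(\mathbf a'\times\mathbf b')\quad\text{and}\quad(\mathbf x\times\mathbf y)\cdot(\mathbf x'\times\mathbf y'), \]
where primes denote pushoffs. Joining two leaves contracts the corresponding vectors by the inner product and multiplies by their linking number. The primes may be ignored when we join leaves of different trees. A connected diagram has either two or four such mixed pairs.

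Suppose there are two. Each tree then has one internal pair, and summing over the choices of that pair turns the trees into
\begin{gather*}
Q(a)|\mathbf b|^2+Q(b)|\mathbf a|^2-2Q(a,b)\,\mathbf a\cdot\mathbf b,\\
2\Big(\omega(x,x)|\mathbf y|^2+\omega(y,y)|\mathbf x|^2-\big(\omega(x,y)+\omega(y,x)\big)\,\mathbf x\cdot\mathbf y\Big).
\end{gather*}
Fully contracting the first expression with $\mathbf x\cdot\mathbf y$ gives $6Q^*(x,y)$, since there are two pairings and three coordinates. The terms $|\mathbf x|^2$ and $|\mathbf y|^2$ behave in the same way. These diagrams thus contribute $12B$.

If there are four mixed pairs, we must contract $|\mathbf a\times\mathbf b|^2$ with $|\mathbf x\times\mathbf y|^2$. Each is a sum of three squared $2\times2$ minors, and only minors in the same two coordinates pair nontrivially. When the matrix of mixed linking numbers is the identity, the three monomials in a squared minor contribute $4+4+4=12$. In general this is multiplied by $\kappa^2$. These diagrams thus contribute $36\kappa^2$.

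It follows that $\delta v=c\,\epsilon(B+3\kappa^2)$ for a universal constant $c$. To find $c$, start with the plumbing bounded by $K_{1,1}$ and tie a trefoil into the band with core $b$. Call the result $F$, and let $J$ be a local crossing circle which unties the trefoil, so that $\kappa=0$. Applying \eqref{eq:crossing} to the twist in the other band gives $v(\partial F)=1-2a_2(b)=-1$, so $\delta v=2$. Tying the trefoil multiplies the torsion by $t-1+t^{-1}$, where $t$ is the meridian of that band. This meridian has $Q^*=2$, so $\var(F)=4$ and $\delta\var=-4$. Lemma~\ref{lem:dvar} now gives $\epsilon B=2$, and hence $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variance}]
By Lemmas~\ref{lem:dvar}, \ref{lem:dw}, and \ref{lem:dv}, each move changes the quantity in the theorem by $\epsilon$ times
\[ -12NB+12(4N-1)\kappa^2-(9N-3)(B+3\kappa^2)+3(7N-1)(B-\kappa^2)=0.\qedhere \]
\end{proof}

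\section{An inequality for the Jones polynomial}\label{sec:inequality}

We begin by extracting two consequences of the hypothesis on Khovanov homology.

\begin{lemma}\label{lem:floer}
Suppose that $\dim\Khr(K;\F)=\det(K)$, and that $\Delta_K(t)$ has degree $1$ and leading coefficient $N$. Then $\Sigma_2(K)$ is an L-space, $K$ has genus $1$, and $\dim\hfk(K,1)=|N|$.
\end{lemma}

\begin{proof}
The spectral sequence of \cite{os-branched} shows that $\Sigma_2(K)$ is an L-space over $\F$, and hence over $\Q$. Dowlin's spectral sequence \cite{dowlin} gives
\[ \dim\hfk(K)\leq\dim\Khr(K;\Q)\leq\det(K)=|N|+|2N-1|+|N|. \]
The dimension of $\hfk(K,i)$ is at least the absolute value of the $t^i$-coefficient of $\Delta_K(t)$, so equality holds for every $i$. The genus is then $1$ by \cite{os-genus}.
\end{proof}

\begin{proposition}\label{prop:d}
Suppose that $K$ bounds a genus-1 surface with the same Seifert form as $F_k$, and that $\Sigma_2(K)$ is an L-space. Then $w(K)\leq w(P_k)$.
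\end{proposition}

\begin{proof}
For an L-space $Y$, Rustamov's formula \cite{rustamov} says that $|H_1(Y)|\,\lambda(Y)=-\sum_{\mathfrak s}d(Y,\mathfrak s)$. Combining this with \eqref{eq:mullins}, we have
\begin{equation}\label{eq:sum-d}
\sum_{\mathfrak s}d(\Sigma_2(K),\mathfrak s)=\frac43w(K)-\frac D2.
\end{equation}
Since $\Sigma_2(K)$ bounds the simply connected, positive definite manifold $X$, Ozsv\'ath and Szab\'o's inequality \cite{os-absolute} gives
\[ d(\Sigma_2(K),\mathfrak s)\leq\min\left\{\tfrac14\big(c_1(\mathfrak t)^2-2\big)\ \middle|\ \mathfrak t\in\mathrm{Spin}^c(X),\ \mathfrak t|_{\partial X}=\mathfrak s\right\}. \]
The sum of the right side over all $\mathfrak s$ depends only on $Q$.

The surface $F_k$ is a checkerboard surface for an alternating diagram of $P_k$. It follows from \cite[\S3]{os-branched} that $\Sigma_2(P_k)$ is an L-space for which all of these inequalities are equalities. The proposition follows by applying \eqref{eq:sum-d} to both knots.
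\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
By Lemma~\ref{lem:floer}, the knot $K$ has genus 1. Any genus-1 Seifert surface $F$ is definite because $\sigma(K)=2$, and its complement has $\dim\SFH(M,\gamma)=N$. If $N=1$, then $K$ is the left-handed trefoil $P_{(0,0,0)}$ by \cite{ghiggini}, and there is nothing to prove. We therefore assume that $N\geq2$.

Choose $F_k$ as in Lemma~\ref{lem:form}. Theorem~\ref{thm:variance} says that
\[ 6N\big(\var(F)-\var(F_k)\big)=(9N-3)\big(v(K)-v(P_k)\big)-(7N-1)\big(w(K)-w(P_k)\big). \]
Since $v(P_k)=w(P_k)$ by Lemma~\ref{lem:vw}, this rearranges to \eqref{eq:key}. Both terms on the right side of \eqref{eq:key} are nonnegative, by Propositions~\ref{prop:voronoi} and \ref{prop:d}. Hence $v(K)\geq w(K)$.

If equality holds then both terms vanish. Thus $S$ is a translate of $S_k$, and
\[ v(K)=w(K)=w(P_k)=v(P_k). \]
Finally, Lemmas~\ref{lem:floer} and \ref{lem:transversal} apply to the alternating knot $P_k$ as well as to $K$. The two sutured Floer homologies therefore consist of one copy of $\Q$ at each point of $S_k$ and of $S$, respectively.
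\end{proof}

\section{Identifying the surface $F$}\label{sec:identify}

In this section we show that the conclusion of Theorem~\ref{thm:inequality} determines the knot when the pretzel is two-bridge.

\begin{theorem}\label{thm:identify}
Let $k=(m-1,n-1,0)$, and let $F$ have the same Seifert form as $F_k$. Suppose that $\SFH(M,\gamma)$ has dimension $mn$ and is supported on a translate of $S_k$. Then $\partial F=K_{m,n}$.
\end{theorem}

We assume these hypotheses for the rest of the section. Let $a,b\subset F$ be simple closed curves which meet once and represent the classes $(1,0,-1)$ and $(0,1,-1)$. We use linking numbers with $a$ and $b$ as coordinates on $H$. After possibly reversing the orientation of $F$, we have
\begin{equation}\label{eq:classes}
a^+=(m,1),\qquad b^+=(0,n),\qquad a^-=(m,0),\qquad b^-=(1,n).
\end{equation}
Up to translation, the support is the rectangle
\[ S=\{0,\dots,m-1\}\times\{0,\dots,n-1\}. \]

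As in \cite{bs}, let $M_F$ be the result of attaching a 2-handle to $M$ along $\gamma$. Its boundary consists of two tori $T_\pm\supset R_\pm$, and $H_1(M_F)=H$.

\begin{lemma}\label{lem:norm}
Every primitive class $u=(u_1,u_2)\in H^1(M_F)$ with $u_1u_2\neq0$ is fibered. The Thurston norm of $M_F$ is
\[ \|u\|=(m-1)|u_1|+(n-1)|u_2|. \]
\end{lemma}

\begin{proof}
Such a class attains its minimum on $S$ at a single corner. By Theorem~\ref{thm:sfh}, it is dual to a groomed surface which decomposes $(M,\gamma)$ into a product $(M',\gamma')$. Cap off any boundary components lying in $\gamma$ with disks in the 2-handle, and call the resulting surface $\Pi\subset M_F$. Then $M_F$ cut along $\Pi$ is obtained from $M'$ by attaching 2-handles along some of its sutures, so it is again a product. Its two ends are the two copies of $\Pi$, extended by collars in $T_\pm$. Thus $\Pi$ is the fiber of a fibration of $M_F$ over the circle.

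The pairs $(M_F,T_-)$ and $(M,R_-)$ have the same torsion. The torus $T_-$ has trivial torsion with respect to $u$, since $u$ is nonzero on $\Lambda_-$. The Milnor torsion of $(M_F,u)$ is therefore $\sum_{s\in S}t^{u(s)}$. For a fibered class, the span of the Milnor torsion is $-\chi(\Pi)=\|u\|$. This proves the formula when $u_1u_2\neq0$, and the general case follows by homogeneity and continuity.
\end{proof}

Given a nonseparating curve $c\subset R_\pm$, let $M[c]$ be the result of attaching a 2-handle to $M$ along $c$. The suture bounds a disk in $\partial M[c]$, so $M[c]$ is also the Dehn filling of $M_F$ along $c\subset T_\pm$.

\begin{lemma}\label{lem:fillings}
The manifolds $M[a^+]$ and $M[b^-]$ are solid tori, and $M[a^-]$ has compressible boundary.
\end{lemma}

\begin{proof}
Take $u=(1,-m)$. By \eqref{eq:classes}, its values on $a^+,b^+,a^-,b^-$ are $0,-mn,m,1-mn$. The fiber thus has $mn$ boundary components on $T_+$, all parallel to $a^+$, and a single one on $T_-$. Its Euler characteristic is $1-mn$ by Lemma~\ref{lem:norm}, so it is planar. It follows that $M[a^+]$ fibers with disk fibers, and is a solid torus. The class $(-n,1)$ shows the same for $M[b^-]$.

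Now take $u=(0,1)$, whose values on $a^+,b^+,a^-,b^-$ are $1,n,0,n$. Choose a norm-minimizing dual surface whose boundary is essential and coherently oriented on each torus. It has one boundary component on $T_+$, and $n$ on $T_-$ which are parallel to $a^-$. A class in $H^1(M_F)$ which vanishes on either of $\Lambda_\pm$ is zero. We may therefore discard closed components, and each remaining component meets both tori. The surface is then connected, with $n+1$ boundary components and norm $n-1$, so it is planar. It caps off to a compressing disk for $\partial M[a^-]$.
\end{proof}

We will use the following theorem of Gabai \cite{gabai} and Scharlemann \cite{scharlemann-reducible}. Suppose that a knot in a solid torus does not lie in a ball, and that some nontrivial surgery on it has compressible boundary. Then the knot is a closed braid.

\begin{lemma}\label{lem:links}
The link $a^+\cup b^-$ is a Hopf link, and $a^-\cup b^+$ is an unlink.
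\end{lemma}

\begin{proof}
Surgery on $a^\pm$ with the surface framing amounts to attaching a 2-handle along $a^\pm$ to each of $M$ and $F\times[-1,1]$, and then gluing the results together. The second piece is a solid torus with core $b$. Thus $M[a^\pm]$ is the result of $m$-surgery on $a^\pm$ in the exterior of $b^\mp$. Similarly, $M[b^-]$ is the result of $n$-surgery on $b^-$ in the exterior of $a^+$.

By Lemma~\ref{lem:fillings}, the manifold $S^3_n(b)$ is the union of a neighborhood of $a^+$ and the solid torus $M[b^-]$. The meridian of this solid torus is the slope which is nullhomologous in it, so it is determined by $n$ and by $\lk(a^+,b^-)=1$. The gluing is therefore the same as it would be for a Hopf link. Hence $S^3_n(b)$ is orientation-preservingly homeomorphic to $n$-surgery on the unknot, and $b$ is unknotted by \cite{kmos}.

The knots $a^\pm$ now lie in the solid tori complementary to $b^\mp$, and each has a nontrivial surgery with compressible boundary. The knot $a^+$ has winding number $1$, so it is a 1-strand closed braid, and $a^+\cup b^-$ is a Hopf link. In particular, $a$ is unknotted. The knot $a^-$ has winding number $0$, so it lies in a ball, and $a^-\cup b^+$ is an unlink.
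\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identify}]
The two links in Lemma~\ref{lem:links} differ by a crossing change at the point $a\cap b$. The oriented resolution of this crossing is a knot $L_0$. It is a band sum of the unlink $a^-\cup b^+$, along a band whose core is the arc $e=(a\cap b)\times[-1,1]$.

Write $\chi(L)$ for the maximal Euler characteristic of a Seifert surface for $L$ without closed components. Scharlemann and Thompson \cite{st} proved that in any skein triple, two of the numbers
\[ \chi(L_+),\quad\chi(L_-),\quad\chi(L_0)-1 \]
are equal and are no larger than the third. Here the first two are $0$ and $2$, so $\chi(L_0)=1$ and $L_0$ is unknotted. A band sum of a split link is unknotted only if the band is trivial \cite{scharlemann-band}. There is therefore a sphere which separates $a^-$ from $b^+$ and meets $e$ once.

The surface $F$ is recovered from thin annuli around $a^-\subset R_-$ and $b^+\subset R_+$ by pushing a small square of each along $e$ until the two squares coincide. We may arrange that they meet on the sphere. This exhibits $F$ as a plumbing of the two annuli, which are unknotted and have framings $m$ and $n$. Hence $\partial F=K_{m,n}$.
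\end{proof}

\section{Detection by Khovanov homology}\label{sec:kh}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:floer}, the knot $K$ has genus 1. Its symmetrized Seifert form has determinant $4mn-1>0$, so $\sigma(K)=\pm2$. Let $K'$ be whichever of $K$ and its mirror has signature $2$. Lemma~\ref{lem:vw} gives
\[ v(K)=w(K)=\tfrac12mn(m+n), \]
so $K'$ realizes equality in Theorem~\ref{thm:inequality}. Let $P_k$ be the resulting pretzel knot. Since $v(K')=v(P_k)$ is positive, we have $K'=K$. Now \eqref{eq:N} and Lemma~\ref{lem:vw} say that
\begin{align*}
mn&=(k_1+1)(k_2+1)(k_3+1)-k_1k_2k_3,\\
mn(m+n)&=mn(k_1+k_2+k_3+2)+k_1k_2k_3.
\end{align*}
As $(m,n)$ is not exceptional, some $k_i$ vanishes, and we may assume that $k_3=0$. Then $k_1+1$ and $k_2+1$ have product $mn$ and sum $m+n$, so after reordering we have $k=(m-1,n-1,0)$. Theorem~\ref{thm:identify} now shows that $K=K_{m,n}$.
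\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kh}]
The knots $K$ and $K_{m,n}$ have the same Jones polynomial, and hence the same determinant and the same value of $a_2=-\frac16V''(1)$. An Alexander polynomial of degree 1 is determined by $a_2$, so their Alexander polynomials agree. Since $K_{m,n}$ is alternating, \cite{mo} gives
\[ \dim\Khr(K;\F)=\dim\Khr(K_{m,n};\F)=\det(K), \]
and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Detection by HOMFLY homology}\label{sec:homfly}

The graded Euler characteristic of $\bar H(K;\F)$ is the HOMFLY polynomial. Rasmussen \cite{rasmussen} constructed a spectral sequence from reduced HOMFLY homology to reduced Khovanov homology. His construction was carried out over $\Q$, and it also works over $\F$; see \cite[\S5]{krasner} and \cite[Appendix~A]{wu}. Thus
\begin{equation}\label{eq:ss}
\dim\Khr(K;\F)\leq\dim\bar H(K;\F).
\end{equation}
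The next lemma is known over $\Q$ for all two-bridge knots \cite{rasmussen}. We give an argument which is independent of the field.

\begin{lemma}\label{lem:homfly}
We have $\dim\bar H(K_{m,n};\F)\leq4mn-1$.
\end{lemma}

\begin{proof}
Let $C(L)$ be the complex computing $\bar H(L;\F)$ from a braid diagram of $L$. For a knot, let $h(L)$ be the dimension of its homology. For a 2-component link, let $h(L)$ be the dimension of the homology of the cone of $x_1-x_2$ on $C(L)$, where $x_1$ and $x_2$ are edge variables on different components.

Present a skein triple $(L_+,L_-,L_0)$ by braids, and let $x_1,x_2$ be the variables on the two incoming edges at the crossing. The crossing change map between the complexes $C(L_\pm)$ is linear in these variables, and its cone is equivalent to the cone of $x_1-x_2$ on $C(L_0)$. This is the skein exact sequence of \cite[\S7]{rasmussen}, and it is defined over $\Z$. If the $L_\pm$ are knots, it follows that $h(L_+)$, $h(L_-)$, and $h(L_0)$ satisfy the triangle inequalities. If $L_0$ is a knot, then taking cones of $x_1-x_2$ once more gives $h(L_-)\leq h(L_+)+4h(L_0)$.

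Over any field, the unknot has $h=1$ and the trefoil has $h=3$. The Hopf link thus has $h\leq4$. By induction, the boundary of an unknotted annulus with framing $j\geq1$ has $h\leq4j$. Adding a twist to either band of the plumbing, we obtain
\[ h(K_{m+1,n})\leq h(K_{m,n})+4n,\qquad h(K_{m,n+1})\leq h(K_{m,n})+4m. \]
The lemma follows by induction, starting from the trefoil $K_{1,1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homfly}]
The knots $K$ and $K_{m,n}$ have the same HOMFLY polynomial, and hence the same Alexander and Jones polynomials. By \eqref{eq:ss} and Lemma~\ref{lem:homfly},
\[ \det(K)\leq\dim\Khr(K;\F)\leq\dim\bar H(K;\F)\leq4mn-1=\det(K). \]
Theorem~\ref{thm:main} now says that $K=K_{m,n}$.
\end{proof}

\appendix
\section{Exceptional pairs}\label{sec:arithmetic}

Exceptional pairs do exist: the triple $(3,3,8)$ shows that $(8,9)$ is one. Here we prove the restriction stated in the introduction.

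\begin{proposition}
If $(m,n)$ is exceptional and $m\leq n$, then $m\geq8$ and $4n^2<m^3$.
\end{proposition}

\begin{proof}
Order the integers in Definition~\ref{def:exceptional} so that $k_1\leq k_2\leq k_3$, and let $j=k_1+k_2+1$. The two equations become
\begin{equation}\label{eq:first}
mn=jk_3+(k_1+1)(k_2+1),\qquad m+n=j+1+k_3+\frac{k_1k_2k_3}{mn}.
\end{equation}
Eliminating $k_3$ gives
\begin{equation}\label{eq:second}
mn(m-j)(n-j)=k_1(k_1+1)k_2(k_2+1).
\end{equation}
The right side is positive and even. It is at most $j^4/16$, because $k_1(k_2+1)$ and $k_2(k_1+1)$ are each at most $j^2/4$. In particular, either $j<m$ or $j>n$.

Suppose that $j<m$. Then
\begin{equation}\label{eq:third}
16\,mn(n-m+1)\leq j^4\leq(m-1)^4.
\end{equation}
For $m\leq7$, this leaves only $(m,n,j)=(6,6,5)$ and $(7,7,6)$. In the first case \eqref{eq:second} forces $k_1=k_2=2$, and then \eqref{eq:first} gives $5k_3=27$. In the second case the left side of \eqref{eq:second} is odd. Thus $m\geq8$. If $4n^2\geq m^3$, then $n\geq\sqrt2\,m$, so that $n(n-m+1)>n^2/4\geq m^3/16$. This contradicts \eqref{eq:third}.

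Suppose instead that $j>n$. Since $k_3\geq k_2\geq(j-1)/2$, equation \eqref{eq:first} gives
\[ mn\geq jk_2+(j-k_2)(k_2+1)>\tfrac34j^2\geq\tfrac34(n+1)^2. \]
Hence $4m>3n+6$. For $m\leq7$ this leaves only $(m,n,j)=(7,7,8)$, where the left side of \eqref{eq:second} is again odd. Thus $m\geq8$, and $4n^2<\frac{64}9m^2<m^3$.
\end{proof}

\end{document}
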